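\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\Sg{{\mathcal S}}
\def\En{{\mathcal E}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mod}{Mod}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Exceptional Times for the Uniform Spanning Tree\\ under a Conservative Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the edges of a uniform spanning tree move like particles: at rate one, each edge jumps to a uniformly chosen position at which it again completes a spanning tree. We show that in $\Z^2$ and $\Z^3$ this dynamics has exceptional times at which the tree falls apart into several infinite trees. These times have Hausdorff dimension $2-2/\beta$, where $\beta$ is the growth exponent of loop-erased random walk. The times at which there is a bi-infinite path have dimension $\max\{2-d/\beta,0\}$. In the plane both dimensions equal $2/5$.

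The stationary measure is not a product measure, and we use no spectral sample. The proof combines a revealment inequality for spanning trees with electrical estimates for the network obtained by contracting most of the tree.
\end{abstract}

\tableofcontents

\section{Introduction}

A stationary process has \emph{exceptional times} for a property if the property fails almost surely at each fixed time but holds at some random times. For percolation with independently updated bits, the notion goes back to \cite{HPS}. Schramm and Steif \cite{SS} proved that critical percolation on the triangular lattice has exceptional times with an infinite cluster. Garban, Pete and Schramm \cite{GPS} showed that these times have dimension $31/36$, and that they also exist on $\Z^2$.

Broman, Garban and Steif \cite{BGS} began the study of noise sensitivity for \emph{conservative} dynamics, in which particles move but are neither created nor destroyed. They asked whether such dynamics have exceptional times \cite[Section 9.4]{BGS}. Garban and Vanneuville \cite{GV} proved that they do for planar percolation under exclusion processes with sufficiently heavy-tailed jumps. All of these works concern planar product measures and rely on the Fourier--Walsh expansion.

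Here we answer the question for the uniform spanning tree, in two and three dimensions, and find the exact dimensions. For this model a conservative dynamics is the only possibility, since all spanning trees have the same number of edges.

\begin{definition}
Let $G$ be a finite connected graph. The \emph{exchange process} $(T_t)_{t\ge0}$ starts from a uniform spanning tree of $G$. Each edge of the current tree is removed at rate one. It is replaced at once by an edge chosen uniformly among all edges of $G$ that join the two resulting components.
\end{definition}

\noindent{\bf Remark:} This is the bases-exchange walk in continuous time, and it is reversible. If spanning trees are replaced by all subsets of a given size, the same rule gives the complete graph exclusion process of \cite{BGS}, up to a constant time change.
\medskip

Throughout, $d\in\{2,3\}$.

\begin{definition}\label{d.limit}
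An \emph{exchange process on $\Z^d$} is a c\`adl\`ag process $(U_t)_{t\geq0}$ of subgraphs of $\Z^d$ which is the limit, in finite-dimensional distributions, of the exchange processes on the tori $(\Z/n\Z)^d$ along some sequence $n\to\infty$.
\end{definition}

Such processes exist (see Section \ref{s.crit}), and our results hold for each of them. At a fixed time, $U_t$ is the uniform spanning tree of $\Z^d$, so it is almost surely connected and has no bi-infinite path. By right-continuity, almost surely every $U_t$ is a forest whose trees are all infinite.

Let $\beta$ be the growth exponent of loop-erased random walk in $\Z^d$. For $d=2$ it equals $5/4$ \cite{K,M}. For $d=3$ it exists and lies in $(1,5/3]$; see \cite{Sh}.

\begin{theorem}\label{t.disc}
For every exchange process on $\Z^d$, almost surely
\[
\dim_H\{t: U_t\text{ is disconnected}\}=2-\frac2\beta>0.
\]
\end{theorem}

\begin{theorem}\label{t.path}
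For every exchange process on $\Z^d$, almost surely
\[
\dim_H\{t: U_t\text{ contains a bi-infinite path}\}=\max\Bigl\{2-\frac d\beta,\,0\Bigr\}.
\]
\end{theorem}

\noindent{\bf Remarks:} 1. In the plane, both sets have dimension $2/5$.

\noindent 2. For $d=3$, simulations give $\beta\approx1.624$ \cite{W}, so the dimensions should be about $0.77$ and $0.15$. Positivity of the second amounts to $\beta>3/2$, which we do not prove.

\noindent 3. We do not address the conjecture in \cite{BGS} on percolation under nearest-neighbor exclusion. A different dynamics for spanning forests of transient graphs, driven by random interlacements, was introduced by Hutchcroft \cite{H}.
\medskip

We now describe the proof. Delete each edge of the tree with probability $s$, and call the resulting forest $F_s$. In the plane, this near-critical forest was studied by Benoist, Dumaz and Werner \cite{BDW}. A vertex typically lies in a component of diameter about $L=s^{-1/\beta}$. We show that exceptional times of dimension at least $1-a$ exist if the exceptional behavior can be forced by a change of measure whose density, as seen by $F_s$, is at most $Cs^{-a}$.

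We build such a change of measure one scale at a time. The scales below $L$ cost what the static exponents predict. The main work is to show that the scales well above $L$ are almost invisible to $F_s$. This is a form of noise sensitivity, and it rests on an inequality for spanning trees modeled on the revealment inequalities of \cite{OS} and \cite{SS}.

Section \ref{s.crit} collects the results that we quote and proves the criterion for exceptional times. Section \ref{s.reveal} contains the revealment inequality. The change of measure is built in Section \ref{s.tilt}. Sections \ref{s.elec} and \ref{s.ns} prove the noise sensitivity estimate, and Section \ref{s.proof} proves the two theorems. Open questions are discussed in Section \ref{s.disc}.

\section{The thinned tree and a criterion for exceptional times}\label{s.crit}

We write $T$ for the uniform spanning tree of a finite graph $G$, by default the torus, and $U$ for that of $\Z^d$. The tree path between $u$ and $v$ is $T[u,v]$, its length is $d_T(u,v)$, and $B_T(u,k)$ is a ball for $d_T$. On the lattice, $|\cdot|$ is the supremum norm and $\Lambda_R=\{z:|z|\le R\}$. We fix an edge $e_0=\{0,y\}$ and define two local events:
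\begin{align*}
\D_\ell&=\{0\text{ and }y\text{ are not joined by a path of at most $\ell$ edges}\},\\
\B_\ell&=\{e_0\text{ is the middle edge of a self-avoiding path of $2\ell+1$ edges}\}.
\end{align*}

Give the edges of $T$ independent uniform labels in $[0,1]$. Let $F_s$ consist of the edges with label larger than $s$, and put $\F_s=\sigma(F_u:u\ge s)$. Given $\F_s$, the tree $T$ is uniform among spanning trees containing $F_s$. Equivalently, $T\setminus F_s$ is the uniform spanning tree of the contracted graph $G/F_s$. The components of $F_s$ are called \emph{cells}. We always write $L=s^{-1/\beta}$.

\subsection{Known results}

Besides Wilson's algorithm and Kirchhoff's formulas \cite{LP}, we use the following facts.

\begin{enumerate}
\item[(F1)] \cite{Ly,LP} For a forest $A$, let $Y_A$ be the orthogonal projection of $\ell^2(E)$ onto the gradients that vanish on $A$. Given $A\subseteq T$, the set $T\setminus A$ is determinantal with kernel $Y_A$. Identifying vertices makes the uniform spanning tree stochastically smaller. Both $T$ and $F_s$ are negatively associated: for nonnegative functions of disjoint sets of edges, all increasing or all decreasing, the mean of the product is at most the product of the means.

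\item[(F2)] \cite{ALOV} On every finite connected multigraph, the exchange process has spectral gap at least $1$.

\item[(F3)] \cite[Chapter 10]{LP} The tree $T$ of the torus converges locally to $U$, which is a one-ended tree. For $d=2$, the duals of the edges not in $U$ form the uniform spanning tree $U^*$ of the dual lattice.

\item[(F4)] (\cite[Theorems 1.1 and 1.2]{BM}, in the form of \cite[Theorem 2.1]{BCK}, for $d=2$; \cite[Sections 5 and 6]{ACHS} for $d=3$.) There are $C,c>0$ such that for all $R,k,\lambda\ge1$,
\[
\P\bigl(B_U(0,R^\beta/\lambda)\not\subseteq\Lambda_R\bigr)+\P\bigl(|B_U(0,k)|<k^{d/\beta}/\lambda\bigr)\le Ce^{-c\lambda^c}.
\]

\item[(F5)] \cite{M,Sh} Run independent simple random walks from $0$ and $y$ until they leave the ball of radius $R$. The second avoids the loop-erasure of the first with probability $R^{\beta-2+o(1)}$.

\item[(F6)] \cite[Theorem 1.1 and Section 2]{BCK} Let $d=2$ and $\theta>0$. There are $\lambda,\lambda',r_0$ such that for $r\ge r_0$ and $k=\lceil r^\beta/\lambda\rceil$, with probability at least $1-\theta$, all $z,z'\in\Lambda_{4r}$ satisfy
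\[
d_U(z,z')\le\lambda r^\beta,\qquad B_U(z,6k)\subseteq z+\Lambda_{r/2},\qquad |B_U(z,k)|\ge r^2/\lambda'.
\]
\end{enumerate}

\noindent{\bf Conventions:} Every estimate on the torus is asserted for $n$ large enough in terms of the scales involved. By (F3), bounds for local events then pass from $U$ to $T$. Constants may depend on the small exponents $\eta,\tau,\kappa$, but not on $n$, $s$ or the scales. A quantity is \emph{negligible} in $R$ if it is $O(R^{-p})$ for every $p$.

\subsection{Two properties of thinning}

Let $\En$ be the Dirichlet form of the exchange process. For a forest $A$ and a signed measure $m$ of total mass zero on the vertices, put
\[
\G_A(m)=\sup\bigl\{\langle m,h\rangle^2:\ \|\nabla h\|\le1,\ \nabla h=0\text{ on }A\bigr\}.
\]
In particular, $R_A(u,v)=\G_A(\delta_u-\delta_v)$ is the effective resistance in $G/A$.

\begin{lemma}\label{l.thin}
On any finite connected multigraph, for all $g$, $m$ and $s\in(0,1]$,
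\[
\E\Var(g(T)\mid\F_s)\le s\,\En(g),\qquad \E\,\G_{F_s}(m)=s\,\G_\emptyset(m).
\]
\end{lemma}

\begin{proof}
The form $\En(g)$ is the expectation of a sum with one term for each $e\in T$. By (F2) in $G/F_s$, the conditional variance is at most the conditional expectation of the same sum restricted to $e\in T\setminus F_s$. Each term is retained with probability $s$, which proves the inequality.

Let $N(A)$ be the number of spanning trees containing $A$. We have $\G_A(m)=-\frac12\sum_{u,v}m(u)m(v)R_A(u,v)$. Hence Kirchhoff's formula gives
\[
\G_A(m)=\frac1{N(A)}\sum_{\Phi\supseteq A}m(\Phi_1)^2,
\]
where $\Phi$ runs over spanning forests with two components, and $\Phi_1$ is either component. Also
\[
\P(F_s=A)=\frac{N(A)}{N(\emptyset)}(1-s)^{|A|}s^{|T|-|A|}.
\]
Multiply these and sum over $A\subseteq\Phi$. Since $|\Phi|=|T|-1$, a single factor $s$ remains.
\end{proof}

\subsection{The criterion}

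Encode the trajectory of each edge by its initial state and the counting measure of its flip times. By stationarity, the mean of this measure is at most twice Lebesgue measure. The encodings are therefore tight as $n\to\infty$. A subsequential limit has no fixed atoms, and it defines a c\`adl\`ag process through the parity of the number of flips. This proves that the processes of Definition \ref{d.limit} exist. Passing to a further subsequence shows that each of them arises in this way.

\begin{proposition}\label{p.crit}
Let $\A_1,\A_2,\ldots$ be local events and let $0<a<1$. Suppose that for each $J$ and all large $n$ there is an $\F_{2^{-J}}$-measurable $Z\ge0$ with $\E Z=1$ and
\[
\E[Z\mid\F_{2^{-j}}]\le C2^{aj}\quad(j\ge0),\qquad \E[Z;\,T\notin\A_\ell]\le\epsilon(\ell,J).
\]
Suppose also that $C$ does not depend on $J$ or $n$, and that $\epsilon(\ell,J)\to0$ as $J\to\infty$ for each $\ell$. Then every exchange process on $\Z^d$ satisfies
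\[
\dim_H\{t:U_t\in\textstyle\bigcap_\ell\A_\ell\}\ge1-a\quad\text{almost surely.}
\]
\end{proposition}

\begin{proof}
Put $f(T)=\E[Z\mid T]$, $q(t)=\E[f(T_0)f(T_t)]$ and $Z_j=\E[Z\mid\F_{2^{-j}}]$. Note that $\|Z_j\|_2^2\le C2^{aj}$. For $t\le1$ choose $i$ with $2^{-i-1}<t\le2^{-i}$. By Lemma \ref{l.thin}, every function $g$ of $T$ satisfies
\begin{align*}
\E[fg]&=\E[Z_ig]+\sum_{j\ge i}\E\bigl[(Z_{j+1}-Z_j)(g-\E[g\mid\F_{2^{-j}}])\bigr]\\
&\le Ct^{-a/2}\bigl(\|g\|_2+\sqrt{t\En(g)}\bigr).
\end{align*}
Take $g=P_tf$, where $P_t$ is the semigroup. By the spectral theorem, $\|g\|_2^2$ and $t\En(g)$ are both at most $q(t)$. Hence $q(t)\le Ct^{-a}$ for $t\le1$. By (F2), $q(t)-1\le Ce^{-t}$ for $t\ge1$.

The rest is the second moment method, as in \cite{SS}. Let $J\to\infty$ slowly along the given sequence of tori, and let $\mu_n(dt)=f(T_t)\,dt$ on $[0,N]$. The total mass of $\mu_n$ has mean $N$ and variance at most $CN$. For $\alpha<1-a$, the $\alpha$-energy of $\mu_n$ has bounded mean.

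Pass to a subsequence, and to a coupling, in which $\mu_n$ and the encoded trajectories converge almost surely. The limit $\mu$ has finite $\alpha$-energy for all $\alpha<1-a$, and so has no atoms. It is nonzero with probability at least $1-C/N$.

Fix $\ell$. Away from finitely many flip times, the indicator of $\{T_t\notin\A_\ell\}$ converges locally uniformly to that of $\{U_t\notin\A_\ell\}$. Fatou's lemma gives
\[
\E\,\mu\{t:U_t\notin\A_\ell\}\le\liminf N\epsilon(\ell,J)=0.
\]
By the energy method, the dimension is at least $1-a$ whenever $\mu\ne0$. Let $N\to\infty$.
\end{proof}

\section{A revealment inequality for spanning trees}\label{s.reveal}

In this section $G$ is any finite connected multigraph.

\begin{definition}
Let $\xi$ be independent of $T$. A set $S=S(\xi,T)\subseteq T$ is a \emph{stopping set} if $S(\xi,T')=S(\xi,T)$ for every spanning tree $T'\supseteq S(\xi,T)$.
\end{definition}

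Given $(\xi,S)$, the tree is then uniform among those containing $S$. Our example will be a union of tree paths whose endpoints are given by $\xi$. If we condition on $A\subseteq T$, then $S\setminus A$ is a stopping set in $G/A$.

For a random variable $\varphi$, write
\[
p_e=\P(e\in T),\qquad D_e=\E[\varphi\mid e\in T]-\E\varphi.
\]
Edges with $p_e=0$ are ignored.

\begin{proposition}\label{p.reveal}
If $\varphi\in[0,1]$ is a function of $(\xi,S)$, then for every set $E'$ of edges,
\[
\sum_{e\in E'}p_eD_e^2\le\max_{e\in E'}\P(e\in S\mid e\in T).
\]
\end{proposition}

\begin{proof}
Let $X=\sum_{e\in T}a_e$, and regard $a$ as a diagonal matrix. With $Y=Y_\emptyset$, (F1) gives
\[
\Var X=\tr(a^2Y)-\tr(aYaY).
\]
The same formula with $Y_S$ gives $\Var(X\mid\xi,S)$. The difference $\Pi=Y-Y_S$ satisfies $0\le\Pi\le Y$. Thus $0\le\tr(a\Pi a\Pi)\le\tr(aYa\Pi)$, and
\[
\Var X-\Var(X\mid\xi,S)=\tr(a^2\Pi)-2\tr(aYa\Pi)+\tr(a\Pi a\Pi)\le\tr(a^2\Pi).
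\]
Now $\E\,\Pi(e,e)=\P(e\in T)-\P(e\in T\setminus S)=\P(e\in S)$. Taking expectations,
\[
\Var\E[X\mid\xi,S]\le\sum_ea_e^2\,\P(e\in S).
\]
Choose $a_e=D_e\one_{e\in E'}$. Let $W$ and $\delta$ denote the left and right sides of the claim. Then
\[
W=\Cov(\varphi,X)=\Cov(\varphi,\E[X\mid\xi,S])\le\sqrt{\delta W}.\qedhere
\]
\end{proof}

This controls only the correlations of $\varphi$ with single edges. To go further we reveal the edges of the tree in random order, as in the localization schemes of \cite{CE}. Let $W(A)$ be the sum $\sum_{e\notin A}p_eD_e^2$ computed under $\P(\,\cdot\mid A\subseteq T)$.

\begin{lemma}\label{l.int}
If $\varphi$ is a bounded function of $(\xi,T)$, then
\[
\Var\E[\varphi\mid F_\epsilon]=\int_\epsilon^1\E W(F_s)\,\frac{ds}s.
\]
\end{lemma}

\begin{proof}
Let $m=|T|$, let $A_j$ consist of the $j$ edges with the largest labels, and put $V_j=\Var\E[\varphi\mid A_j]$. Given $A_j$, the next edge is $e$ with probability $\P(e\in T\mid A_j)/(m-j)$. Hence
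\[
V_{j+1}-V_j=\frac{\E W(A_j)}{m-j}.
\]
Let $b_j(s)$ be the ${\rm Bin}(m,1-s)$ probabilities. The function $V(s)=\Var\E[\varphi\mid F_s]$ equals $\sum_jb_j(s)V_j$. It satisfies $V(1)=0$ and
\[
-sV'(s)=\sum_{j<m}b_j(s)(m-j)(V_{j+1}-V_j)=\E W(F_s).\qedhere
\]
\end{proof}

\section{The tree seen from an edge on a long path}\label{s.tilt}

\subsection{Static estimates}

Let $\kappa>0$ be small and put $k(R)=\lfloor R^{\beta-\kappa}\rfloor$. Call a vertex $z$ \emph{$R$-regular} if, with $k=k(R)$,
\[
B_T(z,4k)\subseteq z+\Lambda_{R/2}\qquad\text{and}\qquad|B_T(z,k)|\ge R^{d-3\kappa}.
\]
Since $d/\beta<3$, (F4) shows that irregularity has negligible probability. Irregularity is the union of an increasing and a decreasing event, both depending only on the edges in $z+\Lambda_R$. For the second event, compute the ball using only those edges.

Suppose that $Q$ has diameter at most $4R$ and consists of $R$-regular vertices. Then
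\begin{equation}\label{e.length}
\text{every path in $T$ has at most $CR^{\beta+2\kappa}$ vertices in $Q$.}
\end{equation}
Indeed, vertices of $Q$ at mutual tree distance more than $2k$ have disjoint balls of radius $k$, so there are at most $CR^{3\kappa}$ of them.

\begin{lemma}\label{l.static}
(i) $\P(T\in\D_\ell)\le\ell^{-(2-\beta)/\beta+o(1)}$.

(ii) The vertices $0$ and $y$ lie in different cells with probability at most $L^{\beta-2+o(1)}$.

(iii) For fixed $\kappa'\in(0,1)$ and $L\le\rho$, the probability that the cell of $0$ leaves $\Lambda_{L\rho^{\kappa'}}$ is negligible in $\rho$.
\end{lemma}

\begin{proof}
The tree dominates the wired spanning tree of a ball. By Wilson's algorithm and (F5), $T[0,y]$ therefore leaves $\Lambda_R$ with probability at most $R^{\beta-2+o(1)}$. Together with \eqref{e.length}, this gives (i).

The probability in (ii) is at most $\E\min\{1,s\,d_T(0,y)\}$. So (ii) follows from (i) and $\beta>1$.

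For (iii), take $R=L\rho^{\kappa'}$ and $\kappa=\kappa'/4$, so that $sk(R)\ge c\rho^{\kappa'/2}$. If $0$ is $R$-regular and its cell leaves $\Lambda_R$, then $F_s$ contains one of the at most $|\Lambda_R|$ tree paths of length $k(R)$ from $0$. Each of them survives the thinning with probability at most $e^{-sk(R)}$.
\end{proof}

Fix $\eta\in(0,1/100)$ and let $\kappa\le\eta/7$. Let $X,X'$ be uniform in $\Lambda_\rho$, independent of each other and of $T$. Define
\[
B(\rho)=\bigl\{e_0\in T[X,X'],\ \ T[X,X']\subseteq\Lambda_\rho,\ \ |X|,|X'|>\rho^{1-\eta/4}\bigr\}.
\]
Let $\bar X,\bar X'$ be independent and uniform in $\Lambda_{2\rho}$. For every $z\in\Lambda_\rho$, translation invariance gives
\[
\P(e_0\in T[X,X'])\le C\,\P(e_0+z\in T[\bar X,\bar X']).
\]
Averaging over $z$ and using \eqref{e.length}, we obtain
\begin{equation}\label{e.Bup}
\P(B(\rho))\le C\rho^{\beta-d+2\kappa}.
\end{equation}
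In the other direction, for large $\rho$,
\begin{equation}\label{e.Blow}
\P(B(\rho)\mid T)\ge\rho^{-7\kappa}\quad\text{if $T\in\B_{k(\rho)}$ and all vertices of $\Lambda_\rho$ are $\rho$-regular.}
\end{equation}
To see this, consider the balls of radius $k(\rho)$ around the two ends of a path witnessing $\B_{k(\rho)}$. They lie on opposite sides of $e_0$ and inside $B_T(0,4k(\rho))\subseteq\Lambda_\rho$. Each has at least $\frac12\rho^{d-3\kappa}$ vertices outside $\Lambda_{\rho^{1-\eta/4}}$.

Since $\kappa$ is arbitrary, \eqref{e.Bup} and \eqref{e.Blow} imply
\begin{equation}\label{e.arms}
\P(T\in\B_\ell)\le\ell^{-(d-\beta)/\beta+o(1)}.
\end{equation}

\subsection{Rare local events along a long path}

Let $\gamma$ be the tree path between two independent uniform vertices of the torus, and let $\nu$ be the law of $T$ given $e_0\in\gamma$. This measure is related to Lawler's two-sided loop-erased walk \cite{La}, but we will not need its convergence. By symmetry, for any function $b$,
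\begin{equation}\label{e.mt}
\nu(b)=\frac d{\E|\gamma|}\,\E\sum_z\one_{e_0+z\in\gamma}\,b(T-z).
\end{equation}
Note that $\E|\gamma|\to\infty$. In particular $\nu(\B_\ell)\to1$ as $n\to\infty$, for each $\ell$.

The event $\{e_0\in\gamma\}$ has vanishing probability. Nevertheless, the following bounds are uniform in large $n$.

\begin{lemma}\label{l.transfer}
(i) The $\nu$-probability that some vertex of $\Lambda_R$ is not $R$-regular is negligible in $R$.

(ii) Let $\tau>0$ be small. Let $b\in[0,1]$ be an increasing function of the edges in $\Lambda_R$ with $\E b\le R^{\beta-d-\tau}$. Then $\nu(b)\le CR^{-\tau/12}$.
\end{lemma}

\begin{proof}
Partition the torus into boxes with sides between $R$ and $2R$, and let $N$ be the number of boxes visited by $\gamma$. Suppose that each box is marked with probability at most $p$, according to an event that depends on the edges within distance $3R$ of it. Suppose also that these events are all increasing or all decreasing. We claim that the number $N'$ of marked boxes visited by $\gamma$ satisfies
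\begin{equation}\label{e.animal}
\E N'\le C(p^{1/d}\,\E N+1).
\end{equation}
This is the greedy lattice animal argument of \cite{CGGK}. Split the boxes into boundedly many classes, such that within each class the events depend on disjoint sets of edges. By H\"older's inequality and negative association, the number $M$ of marked boxes in a fixed family of $j$ boxes satisfies $\E e^M\le e^{Cpj}$.

Group the boxes into blocks with sides of order $p^{-1/d}$ boxes. Then $\gamma$ meets a connected family of $m\le C(p^{1/d}N+1)$ blocks. There are at most $C^j$ connected families of $j$ blocks containing the starting point of $\gamma$, and this point is independent of $T$. Summing over the families gives $\E e^{N'-C'm}\le1$ for a large constant $C'$. Jensen's inequality proves \eqref{e.animal}.

Let $N_1$ count the visited boxes that lie within distance $R$ of an irregular vertex. By \eqref{e.animal}, $\E N_1$ is at most a negligible multiple of $\E N$, plus a constant. Since $N\le|\gamma|+1$, part (i) follows from \eqref{e.mt}.

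For (ii), use regularity with $\kappa=\tau/(12d)$. If $|\gamma|\ge k(R)$, then each of the other $N-N_1$ visited boxes has at least $k(R)$ edges of $\gamma$ within distance $R$. Hence, for large $R$,
\[
\E N\le CR^{\kappa-\beta}\,\E|\gamma|+C_R,
\]
where $C_R$ does not depend on $n$.

Mark a box $Q$ if $\sum_{z\in Q}b(T-z)>R^{\beta-\tau/2}$. This event is increasing and has probability at most $CR^{-\tau/2}$. Let $N_2$ count the marked boxes visited by $\gamma$. By \eqref{e.length},
\[
\sum_z\one_{e_0+z\in\gamma}\,b(T-z)\le R^{\beta-\tau/2}N+CR^{\beta+2\kappa}N_2+CR^dN_1.
\]
Now \eqref{e.mt} and \eqref{e.animal} give, for large $n$,
\[
\nu(b)\le CR^{3\kappa-\tau/(2d)}=CR^{-\tau/(4d)}.\qedhere
\]
\end{proof}

\subsection{The change of measure}

Fix $\tau\in(0,\eta/20]$ and take $\kappa=\tau^2/400$. Let $\rho_1$ be a large constant, and set
\[
\rho_{i+1}=\rho_i^{1+\tau},\qquad M_i=\rho_i^{d-\beta+\tau}.
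\]
Choose independent uniform points $X_i,X_i'\in\Lambda_{\rho_i}$, and use them to define the events $B(\rho_i)$. Put
\[
S_i=\bigcup_{j\le i}T[X_j,X_j'],\qquad A_i=\bigcap_{j\le i}B(\rho_j).
\]
Let $\Sg_i$ be generated by $S_i$ and the first $i$ pairs of points. Then $S_i$ is a stopping set and $A_i\in\Sg_i$.

\begin{proposition}\label{p.tilt}
For every $K$ and all large $n$ there is a nonnegative $(\Sg_i)$-martingale $(g_i)_{i\le K}$ of mean one such that $g_i=0$ outside $A_i$ and
\[
\E[g_i;\,g_i>M_i]\le C\rho_i^{-\tau/24}.
\]
The constants $C$ and $\rho_1$ do not depend on $K$.
\end{proposition}

\begin{proof}
Let $q_j=\P(B(\rho_j)\mid T)$, and let $H$ be the event that $q_j\ge\rho_j^{-7\kappa}$ for all $j\le K$. By \eqref{e.Blow} and Lemma \ref{l.transfer}(i), $\nu(H)\ge1/2$ if $\rho_1$ is large enough. Define
\[
g=\frac{d\nu}{d\P}(T)\,\frac{\one_H}{\nu(H)}\prod_{j\le K}\frac{\one_{B(\rho_j)}}{q_j},\qquad g_i=\E[g\mid\Sg_i].
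\]
Given $T\in H$, the factors in the product are independent and have mean one. Thus $\E g=1$.

Let $b(T)=\P(g_i>M_i\mid T)$, so that $\E b\le1/M_i$. Once the points are fixed, the event $\{g_i>M_i\}$ says that $T$ contains a member of a certain family of edge sets in $\Lambda_{\rho_i}$. This is because $S_i$ is a stopping set and $g_i$ vanishes outside $A_i$. Hence $b$ is an increasing function of the edges in $\Lambda_{\rho_i}$. Lemma \ref{l.transfer}(ii) gives
\[
\E[g_i;\,g_i>M_i]\le2\nu(b)\prod_{j\le i}\rho_j^{7\kappa}\le C\rho_i^{14\kappa/\tau-\tau/12}\le C\rho_i^{-\tau/24}.\qedhere
\]
\end{proof}

\section{Electrical estimates for the contracted forest}\label{s.elec}

A \emph{crossing} of the annulus $A(z,R)$ is a lattice path from $\{|\cdot-z|\le R\}$ to $\{|\cdot-z|\ge2R\}$. Let $\Mod(z,R)$ be the infimum of $\sum_ew(e)^2$ over the weights $w\ge0$ that vanish on $F_s$ and give every crossing length at least one. It is increasing in $F_s$ and depends only on the edges of the annulus.

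Suppose that $\Mod(z,R)$ is finite. Take an optimal $w$, and truncate at one the $w$-distance from $z+\Lambda_R$. This gives a \emph{cutoff} $\chi\in[0,1]$ which is constant on cells and satisfies
\[
\chi=0\text{ on }z+\Lambda_R,\qquad \chi=1\text{ on }\{|\cdot-z|\ge2R\},\qquad\|\nabla\chi\|^2\le\Mod(z,R).
\]

For $d=2$, a \emph{dual crossing} is a crossing in the dual lattice that uses no edge dual to $F_s$. Let $\Mod^*(z,R)$ be the infimum of $\sum w^2$ over the weights that give every dual crossing length at least one. It is decreasing in $F_s$.

\begin{lemma}\label{l.planar}
Let $d=2$. There are $C_0,C,c>0$ such that for all $s\in(0,1]$ and $R\ge L$,
\[
\P\bigl(\Mod(0,R)>C_0/s\ \text{ or }\ \Mod^*(0,R)>C_0s\bigr)\le Ce^{-cR/L}.
\]
\end{lemma}

\begin{proof}
We work with $U$. We first show that each bound holds with probability at least $1-4\theta$ at some scale $r\asymp L$. Here $\theta>0$ is arbitrary, and the constants depend on it.

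Assume that the event in (F6) holds for both $U$ and $U^*$. Take a maximal subset of $\Lambda_{2r}$ whose points are at mutual $d_U$-distance more than $2k$. By the volume bound, this net has a bounded number of points. Let $\Sigma$ consist of the edges in $\Lambda_{2r}$ that lie on tree paths between net points. Then $|\Sigma|\le Cr^\beta$. Divide each of these paths into consecutive \emph{pieces} of $k$ edges. The number of pieces is bounded.

A minimal crossing of $A(0,r)$ in $U$ has more than $6k$ edges, and its ends are within tree distance $2k$ of the net. It therefore shares more than $2k$ consecutive edges with a path between net points. So it contains more than $2k$ edges of $\Sigma$, including a whole piece.

Let $d_\Sigma(u,v)=|U[u,v]\cap\Sigma|$. The lattice edges whose endpoints are separated in $U$ by a given $e\in\Sigma$ are dual to the cycle that $e^*$ closes in $U^*$. There are at most $1+\lambda r^\beta$ of them. Hence
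\begin{equation}\label{e.sum}
\sum_{u\sim v}d_\Sigma(u,v)\le Cr^{2\beta}.
\end{equation}

\emph{The primal bound.} Take $r=\lceil K_0L\rceil$ with $K_0$ large. With conditional probability at least $1-\theta$, every piece loses an edge in the thinning. Put $w(uv)=1$ if $U[u,v]$ meets $\Sigma\setminus F_s$, and $w(uv)=0$ otherwise. This weight vanishes on $F_s$. A crossing of $w$-length zero would produce a crossing in $U$ that avoids $\Sigma\setminus F_s$, which is impossible. By \eqref{e.sum}, the conditional mean of $\sum w^2$ is at most $Csr^{2\beta}\le C'/s$. Apply Markov's inequality.

\emph{The dual bound.} Take $r=\lfloor L/K_0\rfloor$. If this is less than $r_0$, then $s$ is bounded below, and we use $r=1$ and a constant weight instead. Otherwise construct $\Sigma$ from $U^*$.

A dual crossing uses edges of $U^*$ together with \emph{extra} edges, which are dual to $U\setminus F_s$. By \eqref{e.sum}, the sum of $d_\Sigma$ over the extra edges has conditional mean at most $Csr^{2\beta}$. For large $K_0$, this sum is thus at most $k$ with conditional probability at least $1-\theta$. The ends of a dual crossing are at $d_\Sigma$-distance more than $2k$. By the triangle inequality, the crossing then uses at least $k$ edges of $\Sigma$. So we may take $w=\one_\Sigma/k$, for which $\sum w^2\le Cr^{-\beta}\le C's$.

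\emph{Larger scales.} The argument is the same for both bounds, and we may assume $R\ge10r$. Tile the relevant lattice by squares of side $r$. Call the square with corner $z$ bad if the bound just proved fails for $A(z,r)$. Squares whose corners agree modulo $5r$ are bad according to disjoint sets of edges. Let $\ell=\lfloor R/(2r)\rfloor$. By negative association, the probability that some self-avoiding chain of $\ell$ squares in $\Lambda_{3R}$ has at least $\ell/2$ bad squares is at most
\[
C\ell^2\,8^\ell(4\theta)^{\ell/50}.
\]
This is at most $Ce^{-\ell}$ for a suitable fixed $\theta$.

If there is no such chain, every crossing of $A(0,R)$ crosses the annuli of at least $\ell/2$ squares that are not bad. Add the weights of all such squares in $\Lambda_{3R}$ and multiply by $2/\ell$. There are $O(\ell^2)$ terms and their supports have bounded overlap, so $\sum w^2$ increases by at most a constant factor.
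\end{proof}

We next bound hitting probabilities in $G/F_s$. Put $D=\rho^{1-\eta/4}$. Call a subtree $S$ of the lattice \emph{large} if it contains $0$, lies in $\Lambda_\rho$, and leaves $\Lambda_D$. Let $\mu$ be the uniform measure on $\Lambda_{\rho'}$, where $\rho\le\rho'\le\rho^2$.

\begin{lemma}\label{l.hit}
Let $L\le\rho^{1-\eta}$. There is a translation invariant rule, depending on $F_s$, that declares each vertex good or bad and has the following properties. A vertex is bad with probability negligible in $\rho$. Suppose that $x$ is good, $S$ is large, and $\Gamma$ is a connected union of cells containing $S$ and a neighbor of $x$, but not $x$. Let $h$ be the probability that simple random walk on $G/F_s$ hits the cell of $x$ before $\Gamma$. Then, for some $c=c(\eta)>0$,
\[
\mu(h)\le C\rho^{-c}+\one_{d=3}\Bigl(\frac{\rho^{1-\eta/2}}s\,\G_{F_s\cup S}(\mu-\delta_0)\Bigr)^{1/2}.
\]
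\end{lemma}

\begin{proof}[Proof for $d=2$]
Call $x$ good if both bounds of Lemma \ref{l.planar} hold for $A(x,R)$, for all integers $R\in[\rho^{1-\eta/2},\rho]$. We use the hole-filling technique. Measure distances from $x$. Let $I(R)$ be the energy of $h$ on the edges inside $\{|z|\ge R\}$, and let $m(R)$ be the maximum of $h$ on $\{|z|\ge2R\}$. We claim that, for integers $R\in[\rho^{1-\eta/2},D/4]$,
\begin{equation}\label{e.hole}
I(4R)\le\frac{C_0}s\,m(R)^2,\qquad m(R)^2\le C_0s\,\bigl(I(R)-I(4R)\bigr).
\end{equation}

Let $\chi$ be the cutoff for $A(x,2R)$. The function $\chi^2h$ is constant on cells and vanishes at $x$ and on $\Gamma$. Hence $\langle\nabla h,\nabla(\chi^2h)\rangle=0$, which can be rewritten as
\[
\|\nabla(\chi h)\|^2=\sum_{u\sim v}h(u)h(v)(\chi(u)-\chi(v))^2.
\]
This gives the first inequality.

For the second, note that $\Gamma$ crosses $A(x,R)$. By the maximum principle, so does a path on which $h\ge m(R)$. Thus $\sum|\nabla h|\ge m(R)$ along every circuit in this annulus that surrounds $x$.

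Let $w$ be optimal for $\Mod^*(x,R)$. For a face, let $\psi$ be its $w$-distance from the faces inside $x+\Lambda_R$, along dual edges that do not cross $F_s$. For each $t\in(0,1)$, the outer boundary of $\{\psi\le t\}$ is a circuit as above. An edge $e\notin F_s$ lies on it for a set of $t$ of measure at most $w(e^*)$, while $\nabla h=0$ on $F_s$. Integrating over $t$ gives
\[
m(R)\le\sum_e|\nabla h(e)|\,w(e^*),
\]
where the sum is over the edges of the annulus. The Cauchy--Schwarz inequality completes the proof of \eqref{e.hole}.

By \eqref{e.hole}, $I(4R)\le\frac{C_0^2}{1+C_0^2}I(R)$. Also $I(4R)\le C_0/s$, because $h\le1$. Iterate from $R=\lceil\rho^{1-\eta/2}\rceil$ up to $D/4$, and then use the second inequality once more. This gives $h\le C\rho^{-c}$ outside $x+\Lambda_D$. Finally, $\mu(x+\Lambda_D)\le C\rho^{-\eta/2}$.
\end{proof}

\begin{proof}[Proof for $d=3$]
Call $x$ good if $\Mod(x,R)\le\rho^{1-\eta/2}/s$ for some integer $R\in[1,\rho^{1-\eta/2}]$.

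Fix $j$ and let $R=4^j\lceil L\rho^{\eta/20}\rceil$. Give weight one to the edges of $A(x,R)$ that join different cells. By Lemma \ref{l.static}(iii), every crossing uses such an edge, except with negligible probability. By Lemma \ref{l.static}(ii), the mean number of these edges is at most
\[
C_j\,\rho^{\eta/5}L^{\beta+1}\le C_j\,\rho^{1-4\eta/5}/s.
\]
So the required bound fails for this $R$ with probability at most $C_j\rho^{-\eta/4}$. The failures for $j=1,\ldots,m$ are increasing events depending on disjoint sets of edges. Since $m$ is arbitrary, negative association shows that $x$ is bad with negligible probability.

Let $x$ be good, let $\chi$ be the corresponding cutoff, and put $\phi=1-\chi$. Let $v$ be the voltage in $G/F_s$ when a unit current enters according to $\mu$, with $\Gamma$ and the cell of $x$ grounded. Then $\|\nabla v\|^2=\mu(v)$, and $v$ vanishes on $S$. Hence $\|\nabla v\|^2\le\G_{F_s\cup S}(\mu-\delta_0)$.

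The current absorbed by each grounded cell is nonnegative, and the cell of $x$ absorbs $\mu(h)$. Summation by parts gives
\[
\mu(h)\le\mu(\phi)-\langle\nabla v,\nabla\phi\rangle\le C\rho^{-3\eta/2}+\|\nabla v\|\,\|\nabla\phi\|.\qedhere
\]
\end{proof}

To use this we need one deterministic bound. Suppose that a connected set $S$ joins $u\in\Lambda_{\rho'}$ to a point at distance at least $r$, where $1\le r\le\rho$. Then
\begin{equation}\label{e.green}
\G_S(\mu-\delta_u)\le Cr^{2-d}\log\rho.
\end{equation}
For $d=2$ this is the usual logarithmic bound on resistances. For $d=3$, replace $\delta_u$ by the uniform measure on points of $S$ at distances $1,\ldots,\lfloor r\rfloor$ from $u$. This does not change $\G_S$. Then use $\G_S\le\G_\emptyset$ and the bound $C/(1+|z|)$ on the absolute value of the Green function of the torus.

\section{Noise sensitivity given a subtree}\label{s.ns}

\begin{proposition}\label{p.ns}
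There is $c_1=c_1(\eta)>0$ with the following property. Let $S$ be a stopping set, let $\Sg=\sigma(\xi,S)$, and let $A\in\Sg$ be an event on which $S$ is large. Let $X,X'$ have law $\mu$, independently of each other and of everything else. Let $\varphi\in[0,1]$ be determined by $\Sg$, $X$, $X'$ and $T[X,X']$, and suppose that $\varphi=0$ unless $T[X,X']\subseteq\Lambda_{\rho'}$. Then, for $\epsilon\ge\rho^{-\beta(1-\eta)}$,
\[
\E\Bigl[\one_A\bigl(\E[\varphi\mid\Sg,F_\epsilon]-\E[\varphi\mid\Sg]\bigr)^2\Bigr]\le C\rho^{-c_1}\,\P(A)+C\rho^{-100}.
\]
\end{proposition}

\begin{proof}
Condition on $\Sg$ and apply Lemma \ref{l.int} in $G/S$. Since $\log(1/\epsilon)\le C\log\rho$, it suffices to bound $\E[\one_AW]$ uniformly in $s\in[\epsilon,1]$. Here $W=\sum p_eD_e^2$ is computed in $G/(F\cup S)$, with $F=F_s$. Call an edge good if both its endpoints are good in the sense of Lemma \ref{l.hit}, and bad otherwise.

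\emph{Good edges.} Root the tree at $S$. The path $T[X,X']$ is contained in the union of $S$ and the branches from $X$ and $X'$ to $S$.

Let $e=\{x,x'\}$ be good. Start Wilson's algorithm at $x'$, and let $\Gamma$ be the union of the cells met by $S$ or by this first branch. The edge $e$ can be directed from $x$ to $x'$ in the tree only if $x\notin\Gamma$. In that case, it is so directed with the probability that a walk from $x$ first enters $\Gamma$ along $e$. The branch from $X$ traverses $e$ in this direction with the probability that a walk from $X$ does the same. The second probability is $h(X)$ times the first, with $h$ as in Lemma \ref{l.hit}.

The other direction is symmetric. So the conditional probability that $e\in T[X,X']$, given $e\in T$, is at most twice the bound of Lemma \ref{l.hit}. By Proposition \ref{p.reveal}, the same is true of the contribution of the good edges to $W$. For $d=3$, Lemma \ref{l.thin} in $G/S$ and \eqref{e.green} give
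\[
\E[\G_{F\cup S}(\mu-\delta_0)\mid\Sg]\le Cs\rho^{-1+\eta/4}\log\rho\qquad\text{on }A.
\]
In both dimensions, the good edges therefore contribute at most $C\rho^{-c}\P(A)$ to $\E[\one_AW]$.

\emph{Bad edges.} A union bound is not available, since $n$ is arbitrarily large compared with $\rho$. Let $E_0$ be the set of edges in $\Lambda_{\rho'}$. The bad edges in $E_0$ make a negligible contribution.

Let $e\notin E_0$, and write $Y=Y_F$ and $Y'=Y_{F\cup S}$. By (F1), the tree of $G/(F\cup S\cup\{e\})$ can be obtained from that of $G/(F\cup S)$ by deleting one edge. Comparing marginals shows that the deleted edge is $e'$ with probability $Y'(e,e')^2/p_e$. Given $\Sg$, $X$ and $X'$, the variable $\varphi$ depends only on $T\cap E_0$. Therefore
\[
p_eD_e^2\le p_e|D_e|\le\|\one_{E_0}Y'\one_e\|^2.
\]

We compare $Y'$ with $Y$. By Lemma \ref{l.static}(iii), all cells meeting $\Lambda_\rho$ lie in $\Lambda_{2\rho}$, except on an event of negligible probability. On that event we use $W\le1$. Otherwise, write $Y\one_e=\nabla v$ with $v(0)=0$. Among the gradients that vanish on $F$ and agree with $\nabla v$ on $S$, the one of least norm is $(Y-Y')\one_e$. One competitor is the gradient of the function that equals $v$ on the cells meeting $S$ and zero elsewhere. On $S$ we have $v^2\le|S|\,\|\one_{E_0}\nabla v\|^2$. Hence
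\[
\|\one_{E_0}Y'\one_e\|^2\le C\rho^{2d}\sum_{e'\in E_0}Y(e,e')^2.
\]
The right side no longer involves $S$. By translation invariance and $\sum_{e'}Y(e,e')^2\le1$, every $e'$ satisfies
\[
\E\sum_{e\text{ bad}}Y(e,e')^2\le d\max_e\P(e\text{ is bad}).
\]
This is negligible, and it remains so after multiplication by $C\rho^{2d}|E_0|$.
\end{proof}

\section{The dimension of the exceptional times}\label{s.proof}

Choose $\tau=\min\{\eta,c_1\}/20$, and let $(g_i)_{i\le K}$ be given by Proposition \ref{p.tilt}. Write $Q_i$ for the measure with density $g_i$ with respect to $\P$. Put
\[
a_\B=\frac{d-\beta+\eta}{\beta(1-2\eta)},\qquad a_\D=\frac{2-\beta+34\eta}{\beta(1-2\eta)}.
\]
With respect to the $\P$-law of $F_s$, the laws of $F_s$ and of $F_s\setminus\{e_0\}$ under $Q_K$ have the densities
\[
Z^\B_s=\E[g_K\mid F_s],\qquad Z_s^\D=s^{-1}\one_{e_0\notin F_s}\,\E[g_K\mid F_s].
\]
Both are $(\F_s)$-martingales as $s$ decreases. For the second, note that $g_K$ vanishes unless $e_0\in T$, and that a label known to be at most $s$ is uniform in $[0,s]$.

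\begin{proposition}\label{p.dens}
There are $C,c>0$, not depending on $K$, such that for $\rho_1^{1-\eta}<L\le\rho_K^{1-\eta}$ and $\A\in\{\B,\D\}$,
\[
\E\bigl[Z_s^\A;\ Z_s^\A>2s^{-a_\A}\bigr]\le Cs^c.
\]
\end{proposition}

\begin{proof}
It suffices to show that the law in question is within $Cs^c$, in total variation, of a measure with density at most $s^{-a_\A}$. Indeed, the left side is then at most half of itself plus $Cs^c$.

Let $i$ be the least index with $L\le\rho_i^{1-\eta}$, and write $\rho=\rho_i$ and $F=F_s$. Then $\rho^{1-2\eta}\le L\le\rho^{1-\eta}$.

\emph{Step 1: the scales above $\rho$.} For $i\le j<K$, apply Proposition \ref{p.ns} at the scales $\rho_j$ and $\rho_{j+1}$, with $S=S_j$, $A=A_j$ and
\[
\varphi=M_{j+1}^{-1}\,g_{j+1}\one_{g_{j+1}\le M_{j+1}}.
\]
Using Proposition \ref{p.tilt}, the Cauchy--Schwarz inequality and \eqref{e.Bup}, we get
\begin{align*}
\E\bigl|\E[g_{j+1}\mid\Sg_j,F]-g_j\bigr|&\le C\rho_j^{-\tau/24}+CM_{j+1}\bigl(\P(A_j)\rho_j^{-c_1/2}+\rho_j^{-50}\bigr)\\
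&\le C\rho_j^{-\tau/24}+C\rho_j^{4\tau+2\kappa-c_1/2}\le C\rho_j^{-c}.
\end{align*}
Summing over $j$, the laws of $F$ under $Q_K$ and $Q_i$ are within $C\rho^{-c}$ of each other. The same then holds for $F\setminus\{e_0\}$. At a further cost of $C\rho^{-c}$, we replace $Q_i$ by its restriction $Q$ to $\{g_i\le M_i\}$. Since $M_i\le s^{-a_\B}$, this proves the case $\A=\B$.

\emph{Step 2: reduction to a resistance bound.} Under $Q$, the law of $F'=F\setminus\{e_0\}$ has density at most
\[
s^{-1}M_i\,\one_{e_0\notin F}\,\P(e_0\in T\mid F)\le s^{-1}M_i\,R_F(0,y).
\]
This is at most $s^{-a_\D}$ when $R_F(0,y)\le r_*:=s\rho^{2-d+33\eta}$. It remains to show that
\begin{equation}\label{e.goal}
Q\bigl(R_{F'}(0,y)>r_*\bigr)\le C\rho^{-c}.
\end{equation}

Let $V=\frac12\rho^{d-12\eta}$ and $R=\rho^{1-3\eta}$. Outside an event of negligible $Q$-measure, all vertices of $\Lambda_R$ are $R$-regular. On $A_i$ this implies $T\in\B_{k(R)}$. As in the proof of \eqref{e.Blow}, each side of $e_0$ then has at least $2V$ vertices of $\Lambda_\rho$ within tree distance $2k(R)$ of its endpoint of $e_0$. The thinning separates any one of them from that endpoint with probability at most $2sk(R)\le2\rho^{-\eta}$. So, except with $Q$-measure $C\rho^{-\eta}$, the components of $0$ and $y$ in $F'$ both have at least $V$ vertices in $\Lambda_\rho$.

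\emph{Step 3: big cells are well connected.} Call a cell of $F$ big if it has at least $V$ vertices in $\Lambda_{2\rho}$. Let $H$ be the event that the resistance between some two big cells exceeds $r_*$.

Let $\mu$ be uniform on $\Lambda_{2\rho}$, and take $u,v\in\Lambda_{2\rho}$ with $|u-v|\ge\rho^{1-7\eta}$. Condition on $T[u,v]$ and apply Lemma \ref{l.thin} and \eqref{e.green}. This gives
\[
\E\bigl[\one_{T[u,v]\subseteq F}\,\G_F(\mu-\delta_u)\bigr]\le\E\,\G_{F\cup T[u,v]}(\mu-\delta_u)\le Cs\rho^{2-d+8\eta}.
\]
For large $\rho$, each big cell contains at least $V^2/2$ such ordered pairs. Therefore
\[
\E\sum_{\mathcal C\text{ big}}\G_F(\mu-\delta_{\mathcal C})\le Cs\rho^{2-d+32\eta}.
\]
Since $\sqrt{\G_F}$ is a seminorm, Markov's inequality gives $\P(H)\le C\rho^{-\eta}$.

Let $H_0$ be the event that the cells of $0$ and $y$ both have at least $V$ vertices in $\Lambda_\rho$, and that the resistance between them exceeds $r_*$. Every translate of $H_0$ by $z\in\Lambda_\rho$ is contained in $H$. Averaging over translations as for \eqref{e.Bup},
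\[
Q(F'\in H_0)\le\frac{M_i}s\,\P\bigl(e_0\in T[X_i,X_i']\setminus F,\ F\in H_0\bigr)\le\frac{CM_i}{s\rho^d}\,\E[N\one_H].
\]
Here $N$ counts the edges of $T[\bar X,\bar X']\setminus F$ with an endpoint in $\Lambda_\rho$. Since $s\rho^\beta\ge1$, \eqref{e.length} and a binomial tail bound show that $N\le s\rho^{\beta+3\kappa}$, except with negligible probability. The right side is thus at most $C\rho^{\tau+3\kappa-\eta}$. Together with Step 2, this proves \eqref{e.goal}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t.disc} and \ref{t.path}]
A forest belongs to every $\D_\ell$ exactly when $0$ and $y$ lie in different trees. By K\"onig's lemma, it belongs to every $\B_\ell$ exactly when $e_0$ lies on a bi-infinite path. Put
\[
\alpha_\D=\frac{2-\beta}\beta,\qquad\alpha_\B=\frac{d-\beta}\beta.
\]
There are countably many edges, and $e_0$ is arbitrary. So it suffices to show, for $\A\in\{\B,\D\}$, that $\{t:U_t\in\bigcap_\ell\A_\ell\}$ almost surely has dimension $\max\{1-\alpha_\A,0\}$.

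\emph{Lower bound.} Assume that $\alpha_\A<1$, and take $\eta$ so small that $a=a_\A<1$. Given a large $J$, choose $K\ge J$ with $\rho_K^{1-\eta}\ge2^{J/\beta}$. Let
\[
H=\bigl\{Z^\A_{2^{-j}}\le2^{aj+1}\text{ for all }j_0\le j\le J\bigr\}.
\]
By Proposition \ref{p.dens} and the martingale property, there is a constant $j_0$, not depending on $J$, for which $\E[Z_{2^{-J}}^\A\one_H]\ge1/2$. Let $Z$ be $Z_{2^{-J}}^\A\one_H$, normalized to have mean one. Then $\E[Z\mid\F_{2^{-j}}]\le2^{aj+2}$ for $j\ge j_0$. Taking conditional expectations gives a constant bound for $j<j_0$.

We check the last hypothesis of Proposition \ref{p.crit}. Let $\A=\B$. Under $Q_K$ we have $T\in\B_\ell$ once $J$ is large, and a witness survives the thinning with probability at least $1-(2\ell+1)2^{-J}$. Hence
\[
\E[Z;\,T\notin\B_\ell]\le\E[Z;\,F_{2^{-J}}\notin\B_\ell]\le2(2\ell+1)2^{-J}.
\]
Let $\A=\D$. Then $Z$ vanishes unless $0$ and $y$ lie in different cells of $F_{2^{-J}}$. If $T\notin\D_\ell$, this requires the deletion of one of at most $\ell$ edges. Hence
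\[
\E[Z;\,T\notin\D_\ell]\le2^{aJ+2}\,\ell\,2^{-J}.
\]
Both bounds tend to zero as $J\to\infty$. By Proposition \ref{p.crit}, the dimension is almost surely at least $1-a_\A$. Now let $\eta\to0$.

\emph{Upper bound.} Consider the stationary process on the torus. It can enter $\D_\ell$ only when an edge of $T[0,y]$ is removed. By Lemma \ref{l.static}(i), the mean rate of entrances is at most
\[
\E[d_T(0,y);\,d_T(0,y)\le\ell]\le\ell^{1-\alpha_\D+o(1)}.
\]
The process enters and leaves $\B_\ell$ at the same mean rate, and leaving requires the removal of an edge from any given witness. By \eqref{e.arms}, this rate is at most
\[
(2\ell+1)\,\P(T\in\B_\ell)\le\ell^{1-\alpha_\B+o(1)}.
\]
In either case, $\A_\ell$ occurs during a given half-open interval of length $1/\ell$ with probability at most $\ell^{-\alpha_\A+o(1)}$. This bound passes to $(U_t)$ by finite-dimensional convergence and right-continuity.

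So the exceptional times in $[0,1)$ are covered by $\ell^{1-\alpha_\A+o(1)}$ intervals of length $1/\ell$, in expectation. By Fatou's lemma and stationarity, their dimension is almost surely at most $\max\{1-\alpha_\A,0\}$.
\end{proof}

\section{Discussion and open questions}\label{s.disc}

\subsection{The infinite-volume process}

The jump rates of the exchange process depend on arbitrarily distant edges. We have not shown that the limit in Definition \ref{d.limit} is unique, and the proofs do not need this.

\begin{question}
Do the exchange processes on the tori converge, and is the limit a Markov process?
\end{question}

\subsection{Dimension four}

The uniform spanning forest of $\Z^4$ is still a single tree, and $\beta=2$. The formula of Theorem \ref{t.disc} suggests that the disconnection times have dimension one. The formula of Theorem \ref{t.path} gives zero, so the existence of times with a bi-infinite path should depend on logarithmic corrections. Our argument does not apply there, because it uses that a tree ball of radius $R^\beta$ has volume $R^{d+o(1)}$ together with the tail bounds (F4), which we have quoted only for $d\le3$.

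\subsection{Local moves}

In the exchange process an edge may jump far. A closer analogue of the nearest-neighbor exclusion process of \cite{BGS} allows an edge to jump only to an adjacent position, provided that the result is a spanning tree. The first inequality of Lemma \ref{l.thin}, which is the link between thinning and dynamics in our proof, is not available for this process.

\begin{question}
Does the nearest-neighbor exchange process have exceptional times?
\end{question}

\end{document}
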